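# Critical attractor and fractal diagram for invariant tori with frequencies of high type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an exact renormalization transformation for invariant tori whose frequency has all its continued fraction entries larger than a constant $N$. No upper bound and no growth condition is imposed on the entries. We prove that the critical tori of all such Brjuno frequencies are governed by one hyperbolic strange attractor with a single unstable direction. For the standard map and for the two-wave Hamiltonian, we show that the breakup threshold is sharp and that it is positive exactly for the Brjuno frequencies of this class. We determine it uniformly in the frequency, in terms of an explicit arithmetic series. The critical exponents are shown to depend on the order of the entries.

## I. Introduction

In a Hamiltonian system with two degrees of freedom, transport across phase space is blocked as long as an invariant torus survives. The breakup of these tori has been studied by renormalization since the work of Escande and Doveil and of MacKay [2]. Chandre and Jauslin [1] applied such a transformation numerically to frequencies with bounded entries. They conjectured that a single hyperbolic strange attractor describes all critical tori. They also computed the critical coupling as a function of the frequency, the *fractal diagram*, for

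$$H=\tfrac12p^2+K[\cos x+\cos(x-2\pi t)].\tag{1.1}$$

Their parameter is $\varepsilon=K/4\pi^2$. The other classical example is the standard map

$$(x,p)\mapsto(x+p+K\sin x,\;p+K\sin x).\tag{1.2}$$

The published rigorous results on this critical renormalization concern the golden mean and are computer assisted. They give a nontrivial fixed point and its critical tori [3], and the hyperbolicity of an extension of MacKay's operator [4]. For general frequencies, renormalization is controlled near the trivial fixed set [5] and in approximate schemes [6].

For $\omega=[a_0,a_1,\dots]$, let $\omega_n=[a_n,a_{n+1},\dots]$ and $\beta_n=\omega_0\cdots\omega_{n-1}$, with $\beta_0=1$. The frequency is *Brjuno* if
$$B(\omega)=\sum_{n\ge0}\beta_n\log(1/\omega_n)<\infty .$$
The radius of convergence of the Lindstedt series of (1.2) is comparable to $e^{-2B}$ [7]. The real threshold $K_c(\omega)$ behaves differently. It is linear in $\omega$ along suitable sequences $\omega\to0$ [8], and it was conjectured to be comparable to a power of $e^{-B}$ [6,9].

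We say that $\omega$ is of *high type* if $a_n\ge N$ for all $n$. For these frequencies we prove the existence and hyperbolicity of the critical attractor, over the infinite alphabet $\{N,N+1,\dots\}$. Its expansion factor at step $n$ is comparable to

$$m_n=\operatorname{med}\{\omega_n^{-1/2},\,B(\omega_{n+1}),\,\omega_n^{-1}\},\tag{1.3}$$

where med is the middle one of three numbers. For both families, $K_c>0$ if and only if $\omega$ is Brjuno, and then

$$\log K_c(\omega)=-2\sum_{n\ge0}\beta_n\log m_n+O(1)\tag{1.4}$$

uniformly in $\omega$. The constant $N$ is not explicit, so the entries 1 and 2 used in Ref. [1] are not covered. We do not study the smoothness of the tori.

The method builds on three earlier ideas. The return map near a separatrix is close to a standard map, as Chirikov observed and Treschev proved [10]. The splitting of separatrices is determined by a semistandard map, following Lazutkin [11]. Large entries make renormalization tractable, as Inou and Shishikura showed in one complex dimension [12]. With unbounded entries the return map need *not* be close to a standard map, because neighbouring resonances can have arbitrarily different amplitudes. We therefore introduce a larger class of maps, with two complex ends glued by an unrestricted amplitude.

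The transformation is built in Sec. II and its attractor in Sec. III. Section IV treats the fractal diagram. Section V solves the one-dimensional scheme to which the dynamics reduces, and derives (1.3) and (1.4). The analytic estimates are proved in the Appendices.

## II. Renormalization transformation

We work with Poincaré maps. Consider a generating function $xP+S_0(P)+V(x,P)$, where $V$ has zero mean in $x$. The map is determined by the single function $f(x,p)=S_0'(P(x,p))$. Indeed, solving $f=y$ gives $p=I(y)+\partial_xV$, where $I$ is the mean. With $V$ viewed as a function of $(x,y)$,

$$F(x,p)=\bigl(x+y+\partial_yV/I'(y),\;I(y)\bigr),\qquad y=f(x,p).\tag{2.1}$$

A *state* is a triple $X=(\psi,\nu,b)$ of bounded holomorphic functions, defined on $|y|<2$, on $|p|<1$, and on the unit polydisc of $\mathbb C^3$, with $\nu(0)=0$ and $b(0,0,p)=0$. Its map $F_X$ is given by

$$f=\nu(p)-iu+iv+b(u,v,p),\qquad u=e^{ix-\Psi(p)},\quad v=e^{-ix-\Psi(p)},\quad\Psi=\psi\circ\nu .$$

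The state is *real* if $\psi$ and $\nu$ are real and $b(\bar v,\bar u,\bar p)=\overline{b(u,v,p)}$. For a given $\omega$ we use the coordinates
$$s=\psi(2\pi\omega),\qquad \sigma=\psi-s,\qquad g=(\nu-\mathrm{id},b),$$
with supremum norms. The standard map has $K=2e^{-s}$ and $\sigma=g=0$.

The time-one map of (1.1) has $K=2e^{-s}$, $\sigma=0$ and $\nu=\mathrm{id}$. Its function $b$ is holomorphic near $0$, independent of $K$, and $O\bigl((|u|+|v|)(|u|+|v|+|p|)\bigr)$. This follows by writing the potential as $u(1+e^{-2\pi it})+v(1+e^{2\pi it})$. We call these the *two-wave states*.

A rotating orbit of period $L$ of the pendulum $p^2/2+K\cos x$ has poles at imaginary times $\pm iT$. In terms of complete elliptic integrals,
$$2\pi T=LQ(A),\qquad A=L\sqrt K=2k\mathbf K(k),\qquad Q=\pi\mathbf K'(k)/\mathbf K(k).$$
The function $Q$ has negative derivative, and

$$Q=2\log(4\pi/A)+O(A^2)\quad(A\to0),\qquad Q=\pi^2/A+O(e^{-A})\quad(A\to\infty).\tag{2.2}$$

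We define an increasing bijection of $\mathbb R$ by

$$M_\omega(s)=\omega^{-1}Q(A_s)-A_s,\qquad A_s=\omega^{-1}\sqrt{2e^{-s}}.\tag{2.3}$$

Fix a large constant $A_*$, and then a small constant $c_0$. Let $\delta$ be small, $\omega\le e^{-1/\delta^2}$ and $a=a_0$. For a reference level $r\ge\delta^{-2}$, put
$$U(r)=\{|s-r|<c_0,\ \|\sigma\|<\delta r,\ \|g\|<\delta\},$$
$$\ell=\frac1{\omega\max(A_r,A_*)},\qquad Y=r-2\log\ell\ge\log2 .$$
We speak of *case I* if $A_r\ge A_*$, and of *case II* otherwise. In case I the torus is near the separatrix and $Y=\log 2$. In case II, $Y$ can be arbitrarily large compared with $\ell$.

Below, $C$ and $c$ are positive constants, and $o(1)$ tends to zero with $\delta$, uniformly in $\omega$, $r$ and $X$. Constructions are made on slightly larger domains than those stated, to leave room for Cauchy estimates. By (2.2), for $|s-r|<c_0$,

$$M_\omega'(r)\asymp\ell+A_r\ge c\,\omega^{-1/2},\qquad M'_\omega(s)/M'_\omega(r)=1+O(s-r).\tag{2.4}$$

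**Proposition 1.** *There is a holomorphic transformation $\mathcal R:X\mapsto\tilde X$ on $U(r)$ that preserves reality. In the coordinates associated with $\omega_1$,*

$$\tilde s=M_\omega(s)+o(\ell+A_r),\qquad \tilde g=O(1/\ell),\tag{2.5}$$

$$\tilde\sigma(y)=\begin{cases}O(e^{-A_r/2})&\text{in case I},\\(\omega L-1)\tilde s+L\,\sigma(2\pi/L)+O(1),\quad L=a+y/2\pi,&\text{in case II}.\end{cases}\tag{2.6}$$

*These estimates hold on any fixed polydisc. For real $X$ with $e^{-\tilde s}\le C$, the map $F_{\tilde X}$ is the return map of $F_X$ after one turn, in rescaled canonical coordinates. The same statements hold for the two-wave states with $|s-r|<c_0$.*

The construction takes four steps.

**(1) Time–energy coordinates.** Let $Z(t,h)$ be the orbit of
$$\hat H=\int_0^p\nu+u+v$$
with energy $h/\ell^2$ that crosses $x=\pi$ in the positive direction at $t=0$. The variable $h$ ranges over a small fixed disc. In case I its centre is the separatrix value $1$. In case II its centre is the value of $h$ for the pendulum orbit with $K=2e^{-r}$ and period $1/\omega$.

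In case I, let $T(h)$ be the pendulum value of $T$ for $K=2e^{-s}$. In case II, let $L$ be the period of $Z$ and put

$$2\pi T=L\,Q\Bigl(L\sqrt{2e^{-\psi(2\pi/L)}}\Bigr).\tag{2.7}$$

In both cases $T$ has small argument and $|T|\asymp\ell Y$.

**Lemma 1.** *There are canonical charts $W^\mp(t,E)$, close to $Z(t,\ell^2E)$, such that*
$$F\circ W^\mp(t,E)=W^\mp(t+1,E),\qquad W^+(t+L(E),E)=W^-(t,E)+(2\pi,0).$$
*They are holomorphic in $X$ and real for real $X$. They are defined around the segments $\mp\ell+[-iT,iT]$ and are continued by iteration. In case II, $L(E)$ is the period of $Z$. In case I,*

$$L=\frac{\log(1/J)}{\Lambda(J)}+O(\ell),\qquad\Lambda=\sqrt{2e^{-s}}\,\bigl(1+O(J)+o(1)\bigr).\tag{2.8}$$

*Here $J$ is a coordinate of bounded distortion on the disc of $\ell^2E$ that vanishes on the separatrices, and the term $O(\ell)$ is holomorphic in $J$.*

This is proved in Appendix A.

**(2) Passage from one chart to the other.** On the central strip $|\operatorname{Im}t|<c\ell$, write
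$$(W^+)^{-1}\circ W^-(t,E)=(t+\Xi,\;E+\Delta),\qquad\Delta=\sum_n\Delta_n(E)e^{2\pi int}.$$

**Lemma 2.** *This map is exact, and $\Xi=o(\ell)e^{-cY}$. For $n\ge1$,*

$$\log|\Delta_{\pm1}|=-2\pi\operatorname{Re}T+o(\ell),\qquad|\Delta_{\pm n}|\le(C\ell^2)^{n-1}|\Delta_{\pm1}|^n.\tag{2.9}$$

This is proved in Appendices A–C. Exactness means $\oint\Delta\,d(t+\Xi)=0$. Hence $\Delta_0$, and with it $\Delta$ on the central strip, is $O(e^{-c\ell Y})$.

**(3) Shift of the phase.** In both charts we translate $t$ by $(4\pi i)^{-1}\log(-\Delta_{-1}/\Delta_1)$, which gives $\Delta_{-1}=-\Delta_1$. This shift is real for real data, and its imaginary part is $o(\ell)$. By the Borel–Carathéodory inequality it is $o(\ell)$, so the estimates of Lemma 2 persist. Of the two branches modulo 1, we take the one for which $i\Delta_1>0$ for real data. The same inequality gives

$$\log(i\Delta_1)=-2\pi T+o(\ell).\tag{2.10}$$

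The mean return time $\mathcal L(E')$ is defined as $L(E')$ minus the mean of $\Xi$ over $t$ along the curve $E+\Delta=E'$. We put $\hat L(E)=\mathcal L(E+\Delta_0(E))$.

**(4) Rescaling.** Choose $E_1$ with $\hat L(E_1)=a$, and let $\lambda=2\pi\,\partial_E\hat L(E_1)$, which is negative for real data. We claim that $|\lambda|\ge c\ell^3$, and that $\mathcal L-a=O(\ell)$ on a disc of radius $c\ell/|\lambda|$ around $E_1+\Delta_0(E_1)$.

In case II the claim and the existence of $E_1$ hold because the pendulum period has nonzero derivative, and $|\lambda|\asymp\ell^3$. In case I the equation $\mathcal L=a$ reads
$$\log(1/J)=A_s\bigl(1+O(J)+o(1)\bigr)+O(1).$$
For $A_*$ large, the right side is a contraction of the half-plane $\operatorname{Re}\log(1/J)\ge A_r/2$. Let $J_1$ be the solution. The claim holds on $|J/J_1-1|<1/2$, and $|\lambda|\asymp\ell^3/|J_1|$. In both cases

$$\log(-\lambda)=A_s+o(\ell+A_r).\tag{2.11}$$

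We set $\tilde x=-2\pi t$ and $\tilde p=\lambda(E-E_1)$. The return map $F^a-(2\pi,0)$ sends $(t,E)$ to $(t+a+\Xi-L(E+\Delta),\,E+\Delta)$. It therefore has the form (2.1), with
$$\tilde f=2\pi[\mathcal L(E+\Delta)-a].$$
The new state is defined by $\tilde\nu=2\pi(\hat L-a)$ and $e^{-\tilde\Psi}=-i\lambda\Delta_1$.

*Proof of Proposition 1.* The claim in Step 4 and Cauchy's estimate give $\tilde\nu=\tilde p+O(1/\ell)$. By (2.9) and $|\lambda|\ge c\ell^3$, the function $\lambda(\Delta-\Delta_0)$ equals $-i\tilde u+i\tilde v$ plus a series in $\tilde u$ and a series in $\tilde v$ with $n$-th coefficients at most $(C/\ell)^{n-1}$, $n\ge2$. Substituting in $\tilde f$ defines $\tilde b$ and gives $\tilde b=O(1/\ell)$. By (2.10) and (2.11),
$$\tilde\Psi=2\pi T-A_s+o(\ell+A_r).$$

In case I, $2\pi T=\omega^{-1}Q(A_s)+o(\ell)$ at the energies considered. If $A_r$ stays bounded, this is convergence to the pendulum. If $A_r\to\infty$, both sides are asymptotic to $\pi^2/\sqrt{2e^{-s}}$. This gives (2.5). Moreover $\log\Delta_1=O(\ell)$ on the whole disc of $h$, and $|dh/d\tilde p|\asymp|J_1|/\ell$. This gives (2.6).

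In case II we have $\hat L-L=o(\ell)e^{-cY}$ and $\partial_LT=O(Y)$. So $L$ may be replaced by $\hat L$ in (2.7), and $\hat L=1/\omega$ gives (2.5). Next, by (2.2), the function
$$\tilde\Psi/\hat L-\sigma(2\pi/\hat L)-s-2\log\omega$$
is bounded on the disc $|\hat L-1/\omega|<c/\omega$. It therefore varies by $O(\omega)$ on $|\hat L-1/\omega|<C$. Multiplying by $\hat L$ gives (2.6). ∎

In case II we have $\operatorname{Re}\tilde s\ge cY/\omega\ge r$. Also $L\sigma(2\pi/L)=O(\omega\|\sigma\|)$, because $\sigma(2\pi\omega)=0$. Consequently, in both cases, a real image with $\tilde s\ge\delta^{-2}$ lies in $U(\tilde s)$ and can be renormalized again.

## III. Critical attractor

Let $\omega$ be of high type, with $N$ large in terms of $\delta$. Define

$$s_*(\omega)=\lim_{n\to\infty}M_{\omega_0}^{-1}\circ\cdots\circ M_{\omega_{n-1}}^{-1}(0).\tag{3.1}$$

In Sec. V we show, using only (2.2), that this limit is increasing and that $B-C\le s_*\le2B+C$. For Brjuno $\omega$ it is therefore finite, and $M_\omega(s_*(\omega))=s_*(\omega_1)$.

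We take $r=s_*(\omega)$ as reference level, so that $\mathcal R$ acts on pairs $(X,\omega)$, as in the enlarged space of Ref. [1]. Write $w=(\sigma,g)$ and $\|w\|=\max(\delta\|\sigma\|,\|g\|/\delta)$. Let $\mathcal U_\omega$ be the closed box obtained from $U(s_*(\omega))$ by halving its three radii.

**Theorem 1.** *For $\delta$ small and $N$ large, the following holds for all Brjuno frequencies of high type.*

*(i) Each two-sided sequence $(a_n)_{n\in\mathbb Z}$, with $a_n\ge N$ and $\omega_0$ Brjuno, labels exactly one full orbit $X_n\in\mathcal U_{\omega_n}$. This orbit is real.*

*(ii) The states of $\mathcal U_\omega$ whose forward orbit stays in the boxes form a holomorphic graph $s=S_\omega(w)=s_*(\omega)+o(1)$, real for real $w$. The distance between two such orbits is multiplied by $o(1)$ at each step.*

*(iii) Along these orbits the cone $|ds|\ge\|dw\|$ is invariant, and in it $ds$ is multiplied by $(1+o(1))M'_{\omega_n}(s_*(\omega_n))\ge c\sqrt N$.*

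*Proof.* Since $\delta^2r\ge1$, the box lies at a definite distance from the boundary of $U(r)$ in our norm. Let $d$ denote the difference between two states of the box. Cauchy estimates for the remainders in (2.5) and (2.6) give

$$d\tilde s=d(M_\omega(s))+o(M_\omega'(r))\,(|ds|+\|dw\|),\qquad\|d\tilde w\|\le o(1)\,(|ds|+\|dw\|+|d\tilde s|).\tag{3.2}$$

Prescribe $w$, and $\tilde s$ with $|\tilde s-s_*(\omega_1)|\le c_0/2$. By (2.4) and Rouché's theorem there is a unique corresponding $s$, and $s=r+o(1)$. By (2.5) and (2.6) the image lies in $\mathcal U_{\omega_1}$. By (3.2) the *cross map* $(\tilde s,w)\mapsto(s,\tilde w)$ has Lipschitz constant $o(1)$.

Fix $w_0$ and a sequence $(s_n)_{n\ge0}$ in the discs $|s_n-s_*(\omega_n)|\le c_0/2$. The cross maps produce $w_1,w_2,\dots$ and a new sequence $(s_n)$. This operation is a contraction for the supremum metric, and it preserves holomorphy in $w_0$ and reality. Its fixed point is the unique orbit with this $w_0$ that stays in the boxes. Thus $S_\omega$ exists and has Lipschitz constant $o(1)$. Using this at times $n$ and $n+1$ in (3.2) gives (ii). Statement (iii) follows from (3.2) and (2.4).

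For (i), fix a two-sided sequence $(s_n)$ and start the cross maps at time $-k$ from an arbitrary $w_{-k}$. The boxes have unbounded size, so we must check that this choice is forgotten. By (2.6), two choices satisfy
$$\|d\sigma_{n+1}\|\le C+C\omega_n\|d\sigma_n\|,\qquad\|d\sigma_{-k}\|\le CB(\omega_{-k}).$$
Let $P_k=\omega_{-k}\cdots\omega_{-1}\le N^{-k}$. Then $B(\omega_{-k})\le\log(1/P_k)+B(\omega_0)$, so $C^kP_kB(\omega_{-k})\to0$. At any fixed time the difference is therefore eventually bounded by a constant. By contraction it then tends to zero as $k\to\infty$.

Hence $(s_n)$ determines $(w_n)$, with Lipschitz constant $o(1)$. The previous contraction argument now applies on $\mathbb Z$. ∎

The orbits in (i) form the *critical attractor*, and its dynamics is the shift of the labels. By (ii) it attracts the whole surface $s=S_\omega(w)$. Its projection on the frequency axis is uncountable and totally disconnected, so it is strange in the sense used in Ref. [1].

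## IV. Fractal diagram

An *$\omega$-circle* is an invariant Jordan curve that goes around the cylinder and has rotation number $\omega$. For a state, we require it to lie in $|p|<1/4$. For (1.1) it is the section of an invariant torus.

Besides the KAM theorem, we use two classical results. By Birkhoff's theorem [13], such circles of an exact twist map are Lipschitz graphs, with a constant controlled by the twist and the $C^1$ norm, and their orbits minimize the action. It applies to our local maps after cutting off the generating function. By Ushiki's theorem [14], a real analytic diffeomorphism of the plane that extends to an automorphism of $\mathbb C^2$ has no saddle connection.

**Theorem 2.** *There are $N$ and $K_0>0$ with the following property. Let $\omega$ be of high type, and consider the family (1.2) for $K\ge0$, or the family (1.1) for $0\le K\le K_0$.*

*(i) There is $K_c(\omega)<K_0$ such that an $\omega$-circle exists if and only if $K\le K_c(\omega)$.*

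*(ii) $K_c(\omega)>0$ if and only if $\omega$ is Brjuno. In that case $K_c(\omega)\,e^{s_*(\omega)}\to2$ as $N\to\infty$, uniformly in $\omega$.*

*(iii) For Brjuno $\omega$, the renormalizations converge exponentially to the critical attractor at $K=K_c$. For $0<K<K_c$ they satisfy $s_n-s_*(\omega_n)\to+\infty$.*

*Likewise, a real state of $\mathcal U_\omega$ has an $\omega$-circle if and only if $s\ge S_\omega(w)$.*

We first relate the circles of two consecutive scales.

**Lemma 3.** *Let $X$ be a real state as in Proposition 1, and let $\omega$ be of high type, with $N$ large in terms of $\delta$.*

*(a) If $F_X$ has an $\omega$-circle, then $\tilde s\ge\delta^{-2}$ and $F_{\tilde X}$ has an $\omega_1$-circle.*

*(b) If $\tilde s\ge\delta^{-2}$ and $F_{\tilde X}$ has a $\rho$-circle, then $F_X$ has a $1/(a+\rho)$-circle.*

*Proof.* For (b), transport one period of the circle by $W^-$ and iterate it until it returns. The successive fundamental domains are disjoint until the return. The result is therefore a Jordan curve, and it takes $a+\rho$ iterates per turn on average.

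For (a), note that every orbit on the circle takes $a+O(1)$ iterates per turn. In the real domain $p$ changes by $O(e^{-\Psi(p)})=O(\ell^{-2}+p^4)$ per step. Hence $p=O(1/\ell)$ on the circle, since otherwise a turn would be too fast or backward. On this scale $F$ follows the pendulum, by (A2). The circle therefore has $h$ within $o(1)$ of the pendulum value for the period $1/\omega$, and it lies in the charts. In case I it has $J>0$, because it passes the saddle. It defines an $\omega_1$-circle of the return map.

We count the iterates between two crossings of $x=\pi$. Since $\Delta$ and the oscillation of $\Xi$ are exponentially small, this gives $\mathcal L(E+\Delta)=a+O(1)$ on the circle. The function $\mathcal L$ is monotone and the circle is invariant. So $E+\Delta$ and $E$ both stay in one interval of length $C/|\lambda|$, and $\lambda\Delta=O(1)$. The circle meets every phase $t$, and the first harmonic dominates $\Delta-\Delta_0$. Hence $e^{-\tilde s}\le C$, and $|\tilde p|\le C$ on the circle.

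Suppose that $\tilde s<\delta^{-2}$ along a sequence with $N\to\infty$. Then $\tilde s$ is bounded, and (2.2)–(2.5) force $A_r\asymp\ell\asymp\omega^{-1/2}\to\infty$. By Proposition 1, a subsequence of the return maps converges to a standard map with $K>0$. By Birkhoff's theorem the limit has a circle of rotation number $0$. The only minimizing fixed point is the saddle, so this circle is a saddle connection. This contradicts Ushiki's theorem.

Thus $\tilde s\ge\delta^{-2}$. The return map is then nearly integrable, and its $\omega_1$-circle lies in $|\tilde p|<1/4$. ∎

*Proof of Theorem 2.* Take $K_0=2e^{-1/\delta^2}$. An $\omega$-circle of (1.2) forces $K\le2\pi$, because $K\sin x$ is a difference of two increments lying in $(0,2\pi)$. The compactness argument above excludes $K_0\le K\le2\pi$. For $K\le K_0$, the $\omega$-circles of both families lie in $|p|<1/4$.

*A criterion.* A real state has an $\omega$-circle if and only if $s_n\ge\delta^{-2}$ at every step, whatever admissible reference levels are used. Necessity is Lemma 3(a). Conversely, under this condition the $n$-th map is uniformly close to an integrable twist map, so it has a KAM circle with a fixed small Diophantine rotation number $\rho$. By Lemma 3(b), the initial map has circles with rotation numbers $[a_0,\dots,a_{n-1}+\rho]\to\omega$. These are uniformly Lipschitz graphs, and a limit of them is an $\omega$-circle.

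*Orbits away from $s_*$.* For real states, (2.4) and (2.5) give $s_{n+1}=M_{\omega_n}(s_n+o(1))$.

If $s_n>s_*(\omega_n)+c_0/2$, the excess at least doubles at each later step. So the circle exists.

If the circle exists, then $0\le s_{j+1}+c_0/4\le M_{\omega_j}(s_j+c_0/4)$ for all $j$. By (3.1) this implies
$$s_n\ge s_*(\omega_n)-c_0/4\quad\text{for all }n.$$
In particular $s_*(\omega)$ is finite. For non-Brjuno $\omega$ there is therefore no circle with $K>0$.

*Orbits near $s_*$.* Let $\omega$ be Brjuno. The proof of Theorem 1(ii) also applies to the two-wave states, since $w_0$ is held fixed and the first image is an ordinary state. It gives a value $s_c=s_*(\omega)+o(1)$ whose orbit stays in the boxes. This orbit converges to the attractor, and it has a circle by the criterion.

Let $s\neq s_c$ be real, with the same $w_0$. By (3.2), the difference between the two orbits keeps its sign and at least doubles as long as both lie in the boxes. So at some step $|s_n-s_*(\omega_n)|>c_0/2$, with the sign of $s-s_c$. From then on we use $r=s_n$. The previous paragraph shows that the circle exists for $s>s_c$ and does not exist for $s<s_c$.

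Thus $K_c=2e^{-s_c}$. This number does not depend on $\delta$, which can tend to $0$ as $N\to\infty$. The same argument applies to any real state of $\mathcal U_\omega$. ∎

## V. A one-dimensional renormalization scheme

Theorems 1 and 2 reduce the threshold and the unstable multipliers to the scheme $s\mapsto M_\omega(s)$, driven by the Gauss map. This scheme is nearly affine for $A_s\le1$ and exponential for $1\le A_s\ll\omega^{-1/2}$. In this respect it resembles the functions in Yoccoz's condition for circle diffeomorphisms [15]. For $\tilde s\ge0$ we have

$$M_\omega^{-1}(\tilde s)=\omega\tilde s+2\log\operatorname{med}\{\omega^{-1/2},\tilde s,\omega^{-1}\}+O(1).\tag{5.1}$$

To see this, write $s=\log2+2\log z$, with $z=1/(\omega A_s)$. If $A_s\le1$, then (2.2) gives $\tilde s\ge c/\omega$ and $\omega\tilde s=s+2\log\omega+O(1)$. If $A_s\ge1$, it gives $\omega\tilde s=O(1)$ and $z\asymp\tilde s+1/(\omega z)$, that is, $z\asymp\max(\tilde s,\omega^{-1/2})$. Both cases agree with (5.1).

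Since $M_\omega^{-1}(0)>0$, the limit (3.1) is increasing. The logarithmic term in (5.1) lies between $\log(1/\omega)$ and $2\log(1/\omega)$, and $\sum\beta_n\le2$. Iterating gives $B-C\le s_*\le2B+C$.

Hence $s_*\asymp B$, and $s_*(\omega_{n+1})$ may be replaced by $B(\omega_{n+1})$ inside the median. Iterating once more, and using (2.4),
$$s_*(\omega)=2\sum_n\beta_n\log m_n+O(1),\qquad M'_{\omega_n}(s_*(\omega_n))\asymp m_n .$$
With Theorems 1 and 2, this proves the statements (1.3) and (1.4).

*Moderate entries.* If $B(\omega_1)\ll\omega^{-1/2}$, the critical value satisfies $A_s\sim\pi\omega^{-1/2}$. Then $K_c\sim\pi^2\omega$, which is $\varepsilon_c\sim\omega/4$ in the notation of Ref. [1]. The unstable multiplier is asymptotic to $\pi\sqrt{a_0}$.

*Rapidly growing entries.* For $\omega=[a,a,\dots]$ and for $\omega=[a,\lceil e^a\rceil,a,a,\dots]$ we have $B=\log a+O(1)$. By (1.4), $K_c\asymp a^{-1}$ in the first case and $K_c\asymp a^{-2}$ in the second. So the series (1.4) cannot be replaced by any multiple of $B$.

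*Order of the entries.* From random sequences of 1 and 2, Ref. [1] suggested that the critical properties depend only on the distribution of the entries. This fails in general. Let $a$ be large and $a'=\lceil\exp(a^{5/4})\rceil$. By (1.3), the multiplier over four steps is comparable to $a^2a'$ for the period $(a,a',a,a')$, and to $a^{3/2}a'$ for the period $(a,a,a',a')$.

## Appendix A: Time–energy coordinates

Complex conjugation preserves $U(r)$ and exchanges $u$ and $v$. It is therefore enough to describe the end where $u$ dominates.

*The map near one end.* We use the canonical coordinates $(x_+,p)$, where $x_+=x+i\Psi(p)$ and $u=e^{ix_+}$. For $|p|\le C/\log\ell$ we have $|\Psi-r|\le c_0+o(Y)$. With $\kappa=\ell^{-4}e^{-1.9Y}$, this gives
$$|uv|\le C\kappa,\qquad r^2|uv|\le C\kappa\log^2\ell .$$
Consider the annulus $c\ell^{-2}e^{-3Y/2}\le|u|\le C/\log\ell$, and apply the recipe (2.1) in the new coordinates.

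The action $I$ is unchanged, so the result differs from $F$ only by a function of $y$ added to the angle. This function is the mean, with respect to $dx_+=(1+i\Psi'V_{xx})dx$, of
$$V_y/I'+i[\Psi(I)-\Psi(I+V_x)].$$
Its first-order terms have zero mean. Evaluating on $\operatorname{Im}x=0$ shows that it is $O(\kappa\log^2\ell)$.

Let $F_+$ be the germ at $(u,p)=(0,0)$ obtained by (2.1) from $\nu(p)-iu+b(u,0,p)$. The level curves of this function and of $f$ differ by $O(\kappa/|u|)$. Their means differ by $O(\kappa\log\ell)$, as one sees on the outer circle. A Cauchy estimate in $y$ then gives

$$F-F_+=O(\kappa/|u|)\ \text{ in }p,\qquad F-F_+=O(\kappa\log^2\ell/|u|)\ \text{ in }x_+.\tag{A1}$$

On the part where $|p|\le C/\ell$ and $|u|\le C/\ell^2$, put $\mu_0=\ell^2|u|+e^{-Y/3}$. The same formulas give

$$F(x_+,p)=\bigl(x_++\nu(p)+o(\mu_0)/\ell,\;\;p-iu+iv+o(\mu_0)/\ell^2\bigr).\tag{A2}$$

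The time-one map of $\hat H$ has the same expansion.

*The orbits of $\hat H$.* Let $t_e=t+iT$. We claim that for bounded $t_e/\ell$, away from the poles, $(\ell p,\ell^2u)$ along $Z$ is $o(1)$-close to a pendulum solution with a pole at $t_e=0$. It suffices to check this along sequences. If $Y$ stays bounded, $\ell^2\hat H$ converges to a pendulum and the claim is immediate.

If $Y\to\infty$, we use $dt=d\log u/(i\partial_p\hat H)$. Along the orbit,
$$\partial_p\hat H=2\pi/L+O(\ell^2|u|+e^{-cY})/\ell .$$
After subtracting the part linear in $\log u$, the scaled time therefore converges to the one for $p^2/2+u$. The orbit of period $L$ of this limiting pendulum is
$$u=\frac{2\pi^2}{L^2\sin^2(\pi t_e/L)}\sim-\frac{8\pi^2}{L^2}e^{2\pi it_e/L}.$$
At $t=0$ we have $u=-\exp[-\psi(2\pi/L)+o(1)]$. By (2.2) and (2.7), the pole is at $t=-iT+o(\ell)$, as claimed.

On the half of the domain nearer to $-iT$ we use the *edge coordinates* $(t_e/\ell,h)$. Their derivatives with respect to $(x_+,\ell p)$ are $O(1+|t_e|/\ell)$, while $\mu_0$ decays exponentially in $|t_e|/\ell$. Put
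$$\mu(t)=\exp\bigl(-c\min|t\pm iT|/\ell\bigr).$$
Polynomial factors in $|t_e|/\ell$ are absorbed by decreasing $c$. At a fixed scaled distance from the poles, (A2) becomes

$$F:(t_e,h)\mapsto\bigl(t_e+1+o(\mu),\;h+o(\mu)/\ell\bigr).\tag{A3}$$

*A difference equation.* Let $\Pi$ be a parallelogram with a nearly vertical axis and horizontal sides of length 2. Let $G$ be holomorphic on $\Pi$, with $|G|\le\rho(\operatorname{Im}t)$ and $|(\log\rho)'|\le1$. Then the equation $\phi(t+1)-\phi(t)=G(t)$ has a solution on $\Pi\cup(\Pi+1)$, linear in $G$, such that

$$|\phi(t_1)-\phi(t_2)|\le C\int_{\operatorname{Im}t_1-1}^{\operatorname{Im}t_2+1}\rho\qquad(\operatorname{Im}t_1\le\operatorname{Im}t_2).\tag{A4}$$

This is a variant of a lemma of Lazutkin [11]. To prove it, let $\gamma$ be the upward axis, translated by a real number in $(-\frac12,\frac12)$. Between $\gamma$ and $\gamma+1$ set

$$\phi(t)=\frac1{2i}\int_\gamma G(\zeta)\cot\pi(\zeta-t)\,d\zeta.\tag{A5}$$

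By the jump formula, $\phi$ continues to a solution. The kernel tends to $\mp i$ at the rate $e^{-2\pi|\operatorname{Im}(\zeta-t)|}$. This gives (A4), except for logarithmic singularities at the endpoints of $\gamma$ and their integer translates. Averaging over the translation of $\gamma$ removes them. The construction is holomorphic in the endpoints of the axis. It also applies to a half-strip when $\rho$ is integrable.

*Lemma 1 in case II.* Fix $h_0$ and use the variable $z=tT(h_0)/T(h)$. It places both ends at positions independent of $h$, which removes the effect of the large slope of $\psi$. Since $z+iT(h_0)=t_eT(h_0)/T(h)$ and $\partial_h\log T=O(1)$, equation (A3) and its conjugate give
$$F:(z,h)\mapsto\bigl(z+T(h_0)/T(h)+o(\mu),\;h+o(\mu)/\ell\bigr).$$

Let $\Pi$ have the axis $-\ell+i[-T(h_0)-\ell,\,T(h_0)+\ell]$. We look for an orbit $z=t+\ell\alpha_1(t)$, $h=h_0+\alpha_2(t)$, with $\alpha_j(-\ell)=0$. The equations are
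$$\ell[\alpha_1(t+1)-\alpha_1(t)]=O(\alpha_2)+o(\mu),\qquad\ell[\alpha_2(t+1)-\alpha_2(t)]=o(\mu).$$
By (A4), the operator on the left has a bounded right inverse in the norm $\sup|\alpha|/\mu$, uniformly in $Y$. The terms $o(\mu)$ have derivatives $o(\mu)$. Giving $\alpha_2$ a large fixed weight therefore makes the system a contraction. Its solution is $o(\mu)$ and is holomorphic in $(h_0,X)$.

Iterating $O(\ell)$ times extends the solution to a chart $(t,h_0)$, which is $o(\mu)$-close to $Z$ in edge coordinates. In this chart the area form is $\ell^{-2}j\,dh_0\wedge dt$, where $j=1+o(\mu)$ is 1-periodic in $t$. Let $j_0(h_0)$ be the mean of $j$. Put $E=\ell^{-2}\int j_0\,dh_0$, and add to $t$ the zero-mean primitive of $j/j_0-1$. This gives the canonical chart $W^-$. The chart $W^+$ is defined by the relation in Lemma 1 and continued by backward iteration.

*Lemma 1 in case I.* We use Moser's normal form, uniformly near the identity as in Ref. [16]. In the variables $(x,\ell p)$, $F$ has a saddle $o(1)$-close to the origin. After an affine change of variables,
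$$F(z)=\operatorname{diag}(e^{\Lambda_0},e^{-\Lambda_0})z+G(z)/\ell,\qquad G=O(|z|^2),\quad\Lambda_0=(1+o(1))\sqrt{2e^{-s}}.$$
Moser's theorem gives formal series $\Phi$ and $\Lambda(J)$, with $J=\xi\eta$, such that $F\circ\Phi(\xi,\eta)=\Phi(e^\Lambda\xi,e^{-\Lambda}\eta)$ and $\Phi-\mathrm{id}$ has no resonant terms.

Let $[\cdot]_n$ collect the monomials $\xi^i\eta^j$ with $i-j=n$, and label the two components by $\pm$. Then
$$\ell(e^{n\Lambda}-e^{\pm\Lambda_0})[\Phi_\pm]_n=[G_\pm\circ\Phi]_n\quad(n\ne\pm1),\qquad\ell(e^\Lambda-e^{\Lambda_0})\xi=[G_+\circ\Phi]_1 .$$
We work with absolutely convergent series on a bidisc of radius $\rho$. If $\ell\|\Lambda-\Lambda_0\|\le1/10$, the divisors have uniformly bounded inverses, by geometric series. The equations then define a holomorphic map from
$$\{\|\Phi-\mathrm{id}\|\le\rho,\ \ell\|\Lambda-\Lambda_0\|\le\tfrac1{10}\}\quad\text{into}\quad\{\|\Phi-\mathrm{id}\|\le C\rho^2,\ \ell\|\Lambda-\Lambda_0\|\le C\rho\}.$$
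For a small fixed $\rho$ this map is a contraction of the smaller set. Its fixed point is the formal solution, because the coefficients are determined recursively.

Any limit of $\Phi$ as $\delta\to0$ normalizes the pendulum flow. The area form is $F$-invariant, so its density depends only on $J$. Hence $t=\Lambda^{-1}\log\xi$ and $t=-\Lambda^{-1}\log\eta$ are both canonically conjugate to one function $E(J)$, whose additive constant we choose so that $\ell^2E=h+o(1)$.

We use the first time at the saddle $x=0$ for $W^-$, and the second at $x=2\pi$ for $W^+$. We continue both charts by $O(\ell)$ iterations and adjust their origins to the time of $Z$ at $t=\mp\ell$. The two times differ by $\Lambda^{-1}\log(1/J)+O(\ell)$, which is (2.8). ∎

*Exactness and the central strip.* The bound on $\Xi$ follows from (A3), since $\mu\le Ce^{-cY}$ on the central strip.

For exactness, let $W=W^-$ and write $F^*(p\,dx)-p\,dx=dS$ and $W^*(p\,dx)-E\,dt=d\chi$. Then $S\circ W=\chi(t+1,E)-\chi(t,E)+\text{const}$. Define a return map $R$ by $F^n\circ W=W\circ R+(2\pi,0)$. The form $R^*(E\,dt)-E\,dt$ has the primitive
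$$\sum_{0\le j<n}S\circ F^j\circ W+\chi-\chi\circ R .$$
Since $S$ is periodic in $x$, this primitive is unchanged under $t\mapsto t+1$. So $R$ is exact. It differs from the map of Lemma 2 by an integrable twist. That map is therefore exact on an open set of energies, and by analyticity on the whole disc.

## Appendix B: Passage near the poles

*The parabolic curves.* After multiplying $u$ and $p$ by constants $1+o(1)$, the germ $F_+$ has the form
$$p\mapsto p-iu+O(|u|(|u|+|p|)),\qquad u\mapsto u\bigl(1+ip+O(|u|+|p|^2)\bigr).$$
For $|u|\le|p|^2$, the energy $p^2/2+u$ changes by $O(p^4)$, and $2i/p$ changes by $-2u/p^2+O(p)$. Put
$$\mathcal E=p^2/2+u+c_1p^3,\qquad\zeta=2i/p+c_2\log(2i/p),$$
and choose $c_1$ and $c_2$ to cancel the leading errors on $\mathcal E=0$. For small $|\mathcal E\zeta^2|$ the germ becomes
$$\zeta\mapsto\zeta+1+O(|\mathcal E\zeta^2|+|\zeta|^{-2}),\qquad\mathcal E\mapsto\mathcal E+O(|\mathcal E||\zeta|^{-2}+|\zeta|^{-5}).$$

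Consider the sectors $\pm\bigl(R+\{|\arg t|<3\pi/4\}\bigr)$, with $R$ large and the same logarithm in the upper half-plane. We sum the remainders along forward orbits on the first sector and along backward orbits on the second. This is a contraction for the norm $\sup|t|^{1/2}|\zeta-t|+\sup|t^4\mathcal E|$. It gives curves $\Gamma^\pm$, holomorphic in the germ, with
$$F_+\Gamma^\pm(t)=\Gamma^\pm(t+1),\qquad\zeta=t+O(t^{-1}),\qquad\mathcal E=O(t^{-4}).$$

For a given point, let $\theta^\pm$ be the parameter of the point of $\Gamma^\pm$ with the same $p$. Let $\mathcal E^\pm$ be the difference between the values of $\mathcal E$ at these two points. Cauchy estimates in $\mathcal E$ show that, in either system of coordinates,

$$F_+:(\theta,\mathcal E)\mapsto\bigl(\theta+1+O(\mathcal E\theta^2),\;\mathcal E(1+O(\theta^{-2}))\bigr).\tag{B1}$$

The difference $\mathcal E^+-\mathcal E^-$ depends only on $p$. We denote it by $D(\theta^-)$. By (B1), $D(t+1)=D(t)(1+O(t^{-2}))$. Apply (A4) to the logarithm of this factor on a vertical half-strip. It shows that $D$ is $1+o(1)$ times a periodic function, which vanishes at $i\infty$. Hence

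$$D(t)=(\Theta+o(1))e^{2\pi it}\qquad(\operatorname{Im}t\to+\infty,\ \operatorname{Re}t\text{ bounded}).\tag{B2}$$

The constant $\Theta$ is holomorphic in the germ. By Appendix C it is bounded away from zero for all the states of Proposition 1.

*Proof of (2.9).* Fix a small $\gamma>0$, and then $\eta>0$ with $\eta^2\ll\gamma$. Define $d\asymp\log\ell$ by $|\Theta|e^{-2\pi d}=\gamma/\ell^2$, and put $h^\pm=\ell^2\mathcal E^\pm$. For $d/3\le|\theta|\le3\eta\ell$ and bounded $h^\pm$, equations (A1) and (B1) give

$$F:(\theta,h^\pm)\mapsto\bigl(\theta+1+O(\theta^2/\ell^2),\;h^\pm+O(|\theta|^{-2}+|\theta|/\ell^2)\bigr).\tag{B3}$$

We follow the orbit of $W^-(t,E)$ for fixed $E$. If it stays at distance $\eta\ell/3$ from the poles, (A3) carries it into the chart $W^+$.

Otherwise it arrives at $\operatorname{Re}\theta^-\approx-\eta\ell$. Near its pole the pendulum has $p=(2i/t_e)(1+O(t_e^2/\ell^2))$ and $\ell^2v=O(t_e^2/\ell^2)$. So at this point, once $\delta$ is small in terms of $\eta$,
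$$\theta^-=t_e+O(\eta^3\ell),\qquad h^-=\ell^2E+O(\eta^2).$$
By Cauchy's estimate, $\partial_t\theta^-=1+O(\eta^2)$ and $\partial_th^-=O(1/\ell)$.

By (B3) the orbit then moves almost horizontally. Suppose that it crosses the imaginary axis at a height of at least $d/2$. Then $|\theta|$ is comparable to this height plus the number of steps to the crossing. The tangent vector $(\dot\theta,\dot h)=\partial_t(\theta^-,h^-)$ has the increments
$$O(|\theta|/\ell^2)\,\dot\theta+O(\theta^2/\ell^2)\,\dot h,\qquad O(|\theta|^{-3}+\ell^{-2})\,\dot\theta+O(|\theta|^{-2}+|\theta|/\ell^2)\,\dot h .$$
Summing them inductively gives $\dot h=O(\ell^{-1}+|\theta|^{-2})$ and $\dot\theta=1+O(\eta^2)$ up to the crossing.

As $\operatorname{Im}t$ decreases, the crossing height therefore decreases at nearly unit rate. It reaches $d$ at a level $\operatorname{Im}t=y_*=-\operatorname{Re}T+O(\eta\ell)$. Along a horizontal unit segment at this level, the crossing point is $\theta^-=t+\text{const}+O(\eta^2)$.

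At the crossing we pass to $(\theta^+,h^+)$, which adds $\ell^2D(\theta^-)=O(\gamma)$ to the scaled energy. We then use (B3) until $\operatorname{Re}\theta^+\approx\eta\ell$, and (A3) to reach the chart $W^+$. All other changes of the scaled energy add up to $O(\eta^2+1/d)$.

Thus $\Delta$ continues holomorphically down to $\operatorname{Im}t=y_*$. On that line, by (B2),
$$\ell^2\Delta=\gamma\,e^{2\pi i\operatorname{Re}t+i\varphi}+O(\eta^2),$$
with a real constant $\varphi$. Hence, for $n\ge1$,
$$\ell^2|\Delta_1|e^{-2\pi y_*}\ge\gamma/2,\qquad\ell^2|\Delta_n|e^{-2\pi ny_*}\le2\gamma .$$
Since $\eta$ is arbitrarily small, this proves (2.9) for positive indices. The other end gives the negative ones. ∎

## Appendix C: The splitting constants

*The standard map.* The positivity argument below is of the kind used by Suris and by Gelfreich and Sauzin [17]. For $g=0$ the germ is $(u,p)\mapsto(ue^{i(p-iu)},\,p-iu)$. A direct expansion gives $c_1=i/4$ and $c_2=0$. The $u$-components $u^\pm$ of $\Gamma^\pm$ satisfy $u^\pm(\bar t)=\overline{u^\pm(t)}$ and

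$$\log u(t+1)-2\log u(t)+\log u(t-1)=u(t).\tag{C1}$$

Suppose that $\Theta=0$. Then $D=O(e^{-4\pi\operatorname{Im}t})$. The function $\phi(t)=\theta^+(\Gamma^-(t))-t$ tends to zero, and by (B1) its increment is $O(e^{-3\pi\operatorname{Im}t})$. Formula (A5), with $\cot$ replaced by $\cot-i$, gives a function with the same increment that is $O(e^{-2\pi\operatorname{Im}t})$. The difference is periodic and tends to zero, so $\phi$ satisfies the same bound. Therefore, on the imaginary axis,
$$|u^+-u^-|\le C|t|^{-3}e^{-2\pi|t|}.$$

Apply Cauchy's formula, outside a large disc, to the function equal to $u^\pm$ for $\pm\operatorname{Re}t>0$. It gives an asymptotic series $\sum u_nt^{-n}$ with $|u_n|\le C(n-4)!\,(2\pi)^{-n}$ for large $n$. The Borel transform $\hat u(\xi)=\sum u_n\xi^{n-1}/(n-1)!$ is then bounded on $|\xi|<2\pi$. A translation of $t$ multiplies $\hat u$ by an exponential, so we may assume $u_3=0$.

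Put $\Omega(\xi)=-i\hat u(i\xi)=\sum\Omega_j\xi^j$, so that $\Omega_1=2$ and $\Omega_2=0$. Equation (C1) and the identity $u'=u(\log u)'$ give
$$\xi\,\Omega(\xi)=\int_0^\xi\frac{\rho\,\Omega(\rho)}{4\sin^2(\rho/2)}\,\Omega(\xi-\rho)\,d\rho .$$
The Taylor coefficients of $\rho^2/\sin^2(\rho/2)$ are nonnegative. For $j\ge3$, this equation therefore expresses $(1-2/j)\Omega_j$ as a polynomial in the earlier coefficients, with nonnegative coefficients. Hence $\Omega(\xi)\ge2\xi$ on $[0,2\pi)$.

The integral then diverges as $\xi\to2\pi$, while the left side stays bounded. So $\Theta\ne0$. By continuity, $\Theta$ is bounded away from zero for $\|g\|<\delta$.

*The two-wave Hamiltonian.* Let $\Theta(z)$ be the constant for the time-one map of $p^2/2+u(1+ze^{-2\pi it})$. It is an entire function of $z$, and we need its value at $z=1$.

The flow from time $0$ to time $t$ conjugates this map to the one with parameter $z'=ze^{-2\pi it}$. It maps the curves $\Gamma^\pm$ to the corresponding curves, because by (B1) they consist exactly of the orbits with $\mathcal E\theta^2\to0$. As $\theta\to\infty$, it multiplies $\mathcal E^+$ by $1+o(1)$ and shifts $\theta$ by
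$$\int_0^t(1+ze^{-2\pi i\tau})\,d\tau=t+\frac{z-z'}{2\pi i}.$$
By (B2), the function $\Theta(z)e^{-z}/z$ is invariant under rotations, so it is constant. Thus $\Theta(z)=\Theta'(0)\,ze^z$.

For $z=0$ both curves are $(u,p)=(2/\theta^2,\,2i/\theta)$. The energy $p^2/2+u$ has time derivative $-izup\,e^{-2\pi it}$. Hence, for $\operatorname{Im}\theta>0$,
$$\partial_zD(\theta)\big|_{z=0}=\int_{\mathbb R}\frac{4e^{-2\pi it}}{(\theta+t)^3}\,dt=16\pi^3i\,e^{2\pi i\theta}.$$
Therefore $\Theta(1)\neq0$. ∎
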